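\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\FF{\mathbb F}\def\GG{\mathbb G}
\def\HH{\mathbb H}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\TT{\mathbb T}\def\UU{\mathbb U}
\def\frkp{\mathfrak p}\def\frko{\mathfrak o}\def\frkg{\mathfrak g}\def\frkh{\mathfrak h}
\def\frkm{\mathfrak m}\def\frkX{\mathfrak X}
\def\calf{\mathcal F}\def\calo{\mathcal O}\def\calh{\mathcal H}\def\calw{\mathcal W}
\def\scra{\mathscr A}\def\scrc{\mathscr C}\def\sfE{\mathsf E}\def\bfe{\mathbf e}
\def\U{\mathrm U}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Mat{\mathrm M}
\def\BC{\mathrm{BC}}\def\Hom{\mathrm{Hom}}\def\Spec{\operatorname{Spec}}
\def\tr{\operatorname{tr}}\def\vol{\operatorname{vol}}\def\diag{\operatorname{diag}}
\def\pr{\mathrm{pr}}\def\d{\mathrm d}\def\vep{\varepsilon}\def\vph{\varphi}
\def\La{\langle}\def\Ra{\rangle}
\numberwithin{equation}{section}
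\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thepart}{\Roman{part}}
\begin{document}

\title[Central $L$-values in congruence classes]{Non-vanishing of central $L$-values for $\U(n+1)\times\U(n)$ in congruence classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take two irreducible mod $p$ Galois representations that are automorphic of trivial weight on definite unitary groups $\U(n+1)$ and $\U(n)$. We prove that they have automorphic lifts with non-zero central Rankin--Selberg $L$-value, provided that a place above $p$ splits and the tame level carries no local obstruction. These lifts are Zariski dense in the product of the spectra of the localized big Hecke algebras. The proof rests on a limit formula for the first moment over a product of two \emph{arbitrary} families in a congruence tower. It shows that any two families of positive density contain a pair with non-zero Gan--Gross--Prasad period.
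\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In their work on Mazur's conjecture, Vatsal \cite{Vat} and Cornut--Vatsal \cite{CV} proved the non-vanishing of central $L$-values of a modular form twisted by anticyclotomic characters of large $p$-power conductor. Characters of $p$-power order are trivial modulo $p$, so these non-zero values are found inside a single congruence class. Generic non-vanishing is expected in other self-dual $p$-adic families of sign $+1$. It was conjectured by Greenberg for Hida families \cite{Gre}, and by Liu for the anticyclotomic twists of ordinary representations of $\U(n+1)\times\U(n)$ \cite{Liu}. When $n\geq2$, even the existence of one non-zero central value in a given congruence class does not seem to have been known.

The purpose of this paper is to prove, for every $n\geq 2$, that non-zero central values exist and are Zariski dense in the family of all automorphic deformations at a split place above $p$. No ordinarity is required. The new point is that a first moment can be evaluated over families about which nothing is known except their size.

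Let $E/F$ be a CM extension. Fix a prime number $p$, an isomorphism $\CC\simeq\overline\QQ_p$ and a place $\frkp\mid p$ of $F$ that \emph{splits} in $E$. We write $\AA$ for the ring of finite ad\`eles of $F$, and $\AA^\frkp$ for its part away from $\frkp$.

\subsection{Automorphic forms and periods}\label{ssec:11}

Let $n\geq2$. Let $V$ be a totally positive definite Hermitian space over $E$ of dimension $n+1$, and $\bfe\in V$ a vector of length one. Put $G=\U(V)$, and let $H$ be the stabilizer of $\bfe$. We identify $G(F_\frkp)$ with $\GL_{n+1}(F_\frkp)$ in such a way that $H(F_\frkp)$ is the upper left $\GL_n(F_\frkp)$. Let $K_r$ and $K_r'$ be their principal congruence subgroups of level $\frkp^r$.

The space $\scra(G)$ of locally constant functions on $[G]=G(F)\backslash G(\AA)$ is the space of automorphic forms of trivial weight. It is the direct sum of its isotypic components $\scra(G)[\pi]$. We say that a pair $(\pi,\sigma)$ is \emph{distinguished} if
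\[\int_{[H]}\vph(h)\overline{\vph'(h)}\,\d h\neq0\]
for some $\vph\in\scra(G)[\pi]$ and $\vph'\in\scra(H)[\sigma]$.

Fix open compact subgroups $U_0=\prod_vU_{0,v}$ of $G(\AA^\frkp)$ and $U_0'=\prod_vU'_{0,v}$ of $H(\AA^\frkp)$. Let $\Pi(G,U_0)$ be the set of classes of irreducible constituents of $\scra(G)$ with a non-zero $U_0$-fixed vector, and define $\Pi(H,U_0')$ likewise. We exclude local obstructions by the following condition:
\begin{enumerate}
\item[(loc)] For each finite place $v$ that does not split in $E$, we have $\Hom_{H(F_v)}(\pi_v,\sigma_v)\neq0$ for Plancherel-almost every pair of irreducible tempered representations $\pi_v,\sigma_v$ with non-zero vectors fixed by $U_{0,v},U'_{0,v}$.
\end{enumerate}

Call a finite place $v\neq\frkp$ \emph{unramified} if $v\nmid 2p$, if $v$ is unramified in $E$, and if $U'_{0,v}$ and $U_{0,v}$ are the stabilizers of self-dual lattices $L_v$ and $L_v\oplus\frko_{E_v}\bfe$. Fix a non-empty finite set $S\not\ni\frkp$ of finite places such that every finite place outside $S\cup\{\frkp\}$ is unramified.

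\subsection{Central values in congruence classes}\label{ssec:12}

Let $\calo$ be the ring of integers of a finite extension of $\QQ_p$. Let $\TT_r$ be the algebra of endomorphisms of the $\calo$-valued functions on $[G]/U_0K_r$ generated by the spherical Hecke operators at the split places outside $S\cup\{\frkp\}$. The big Hecke algebra is $\TT=\varprojlim_r\TT_r$. Each $\pi\in\Pi(G,U_0)$ gives a homomorphism $\lambda_\pi:\TT\to\overline\QQ_p$. We define $\TT'$ and $\lambda_\sigma$ for $H$ in the same way.

To $\pi$ are attached a regular algebraic conjugate self-dual base change $\BC(\pi)$ to $\GL_{n+1}$ over $E$ and a semisimple Galois representation $\rho_\pi:\mathrm{Gal}(\overline E/E)\to\GL_{n+1}(\overline\QQ_p)$, whose Frobenius polynomials at split places are given by $\lambda_\pi$. If $\rho_\pi$ is irreducible, then $\BC(\pi)$ is cuspidal (see \cite[Corollaire 5.3]{Lab}, \cite{KMSW,CH} and \cite[\S2]{Gue}). We write $\bar\rho_\pi$ for the semisimplified reduction over $\overline\FF_p$.

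Given $\pi_0\in\Pi(G,U_0)$ and $\sigma_0\in\Pi(H,U_0')$, let $\frkm$ and $\frkm'$ be the kernels of the reductions of $\lambda_{\pi_0}$ and $\lambda_{\sigma_0}$. We enlarge $\calo$ so that their residue fields are that of $\calo$.

\begin{theorem}\label{thm:11}
Assume {\rm(loc)}, and assume that $\bar\rho_{\pi_0}$ and $\bar\rho_{\sigma_0}$ are irreducible. Then there exist $\pi\in\Pi(G,U_0)$ and $\sigma\in\Pi(H,U_0')$ such that
\begin{align*}
\bar\rho_\pi&\simeq\bar\rho_{\pi_0}, & \bar\rho_\sigma&\simeq\bar\rho_{\sigma_0}, & L\bigl(\tfrac12,\BC(\pi)\times\BC(\sigma)^\vee\bigr)&\neq0.
\end{align*}
Moreover, these pairs are Zariski dense in $\Spec(\TT_\frkm\otimes_\calo\TT'_{\frkm'})$.
\end{theorem}

The corresponding statement for periods needs no residual hypothesis.

\begin{theorem}\label{thm:12}
Assume {\rm(loc)}. For every non-zero $t\in\TT\otimes_\calo\TT'$ there is a distinguished pair $(\pi,\sigma)\in\Pi(G,U_0)\times\Pi(H,U_0')$ such that $(\lambda_\pi\otimes\lambda_\sigma)(t)\neq0$.
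\end{theorem}

\subsection{Families of positive density}\label{ssec:13}

The density at level $r$ of a subset $\calf$ of $\Pi(G,U_0)$ is
\[\delta_r(\calf)=\frac{\sum_{\pi\in\calf}\dim\scra(G)[\pi]^{U_0K_r}}{\dim\scra(G)^{U_0K_r}}.\]
We define $\delta_r'$ for $H$ similarly. Both theorems are deduced from the following result.

\begin{theorem}\label{thm:13}
Assume {\rm(loc)}. For every $\epsilon>0$ there is an integer $r_0$ with the following property. If $r\geq r_0$, and if $\calf\subset\Pi(G,U_0)$ and $\calf'\subset\Pi(H,U_0')$ are any subsets with $\delta_r(\calf)\geq\epsilon$ and $\delta_r'(\calf')\geq\epsilon$, then $\calf\times\calf'$ contains a distinguished pair.
\end{theorem}

\begin{remark}\label{rem:11}
\begin{enumerate}
\item The requirement in (loc) holds at unramified places (see \S\ref{ssec:53}), and nothing is required at split places. It also holds at a place ramified in $E$ where both groups are quasi-split and both levels are special maximal compact subgroups. Indeed, almost every pair then consists of principal series in general position, to which the local Gan--Gross--Prasad conjecture \cite{BP} applies.
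\item Zhang \cite[Theorem 1.2]{Zha} and Beuzart-Plessis, Liu, Zhang and Zhu \cite[Theorem 1.9]{BLZZ} found, for a given representation of $\GL_{n+1}$, some representation of $\GL_n$ with non-zero central value. Averages of periods were computed by Nelson and Venkatesh \cite{NV} in all ranks, and by Michel, Ramakrishnan and Yang \cite{MRY} for $\U(2,1)\times\U(1,1)$. See \cite{SO} for definite orthogonal groups. The families in these works are cut out by conditions on complex local parameters, which do not detect congruences. The $p$-adic method of Januszewski \cite{Jan} needs a non-central critical value, and there is none in our situation.
\item Both $\pi$ and $\sigma$ vary in our theorems, and they need not be ordinary. We therefore do not prove the conjectures of Greenberg and Liu. The tensor products above are not completed, and the integer $r_0$ is not effective.
\end{enumerate}
\end{remark}

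The proof has four parts:
\begin{itemize}
\item non-concentration of the kernel of a spectral projection along $H$;
\item quantum ergodicity for the part of the kernel that remains;
\item positivity of the local Ichino--Ikeda integrals;
\item a rank estimate over the Iwasawa algebra of $\GL_{n+1}$.
\end{itemize}
We now explain how they fit together.

\subsection{The first moment}

Let $P$ and $P'$ be the projections onto $\calf$ and $\calf'$ at level $r$. The sum of the squares of the periods over $\calf\times\calf'$ is the inner product of their kernels on $[H]\times[H]$. By the Ichino--Ikeda formula \cite[Theorem 1.10]{BLZZ}, its stable terms are weighted central values. The trace formula does not compute these kernels. We use only the fact that $P$ commutes with $G(\AA)$.

Since $P$ commutes with translations at $\frkp$, it is a matrix of distributions on $K_0/K_r$. We show that the part of this matrix lying on $H$ is concentrated in very small neighborhoods of rational points. Hecke operators were used to prevent concentration by Rudnick--Sarnak \cite{RS} and Bourgain--Lindenstrauss \cite{BL}. Our argument, which commutes $P$ with unitary operators that escape from the stabilizers of subspaces, is modeled on Popa's intertwining technique \cite{Pop}. The entries near rational points are then evaluated by averaging over Hecke operators, as in the proof of quantum ergodicity by Brooks, Le Masson and Lindenstrauss \cite{BLL}.

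\subsection{Local densities}

It follows that the first moment depends in the limit only on the local statistics of the two families. These are described by densities with respect to Plancherel measure. At $\frkp$ we rescale the group to its Lie algebra, as in the orbit method of \cite{NV}. The limit pairs the two densities against a product of local measures, and we prove that it is positive at a suitable level. Finally, an element of $\TT$ is a matrix of $p$-adic measures on a congruence subgroup. This forces its non-vanishing locus to have positive density.

\section*{Notation}

Let $\frko$ be the ring of integers of $F_\frkp$ and $\varpi$ a prime element. Put $K=K_0=\GL_{n+1}(\frko)$. A prime on a symbol marks the object attached to $H$. We write $G_v=G(F_v)$, $R$ for right translation, and $e_U$ for averaging over a compact subgroup $U$. The compact spaces $[G]$ and $[H]$ carry their invariant probability measures.

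We regard $\frkg=\Mat_{n+1}(F_\frkp)$ and its upper left block $\frkh=\Mat_n(F_\frkp)$ as additive groups, with the subgroups $\frkg_0$ and $\frkh_0$ of integral matrices. The upper left block of $\xi\in\frkg$ is denoted by $\xi'$. Put
\begin{align*}
\GG&=G(\AA^\frkp)\times\frkg, & \HH&=H(\AA^\frkp)\times\frkh, & \vep_r(X)&=1+\varpi^rX\quad(X\in\frkg).
\end{align*}
For fixed $X$ we have $\vep_r(X)\in K$ when $r$ is large.

In Sections \ref{sec:2}--\ref{sec:5} we fix arbitrary sequences of subsets $\calf_r\subset\Pi(G,U_0)$ and $\calf_r'\subset\Pi(H,U_0')$, and a non-principal ultrafilter $\omega$ on the positive integers. We write $\lim_\omega$ for the limit in $r$ along $\omega$. Let $P_r$ be the orthogonal projection of $\scra(G)$ onto $\bigoplus_{\pi\in\calf_r}\scra(G)[\pi]$. It commutes with $G(\AA)$.

\part{Global Theory}

\section{Spectral kernels}\label{sec:2}

\subsection{Levels}

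\begin{definition}\label{def:21}
A \emph{level} is a subgroup $\UU=U\times\varpi^c\frkg_0$ of $\GG$, where $c\geq0$ and $U=\prod_vU_v$ is an open subgroup of $U_0$ such that
\begin{itemize}
\item $U_v=U_{0,v}$ for $v\notin S$, and $U_v$ is torsion-free for some $v\in S$;
\item $U':=U\cap H(\AA^\frkp)$ is contained in $U_0'$.
\end{itemize}
We put $\UU'=\UU\cap\HH$, $X_r=[G]/UK_{r+c}$ and $X_r'=[H]/U'K'_{r+c}$.
\end{definition}

Since $G(F)$ is discrete in $G(\AA)$, its intersection with a conjugate of $UK$ is finite and torsion-free. Thus $UK$ acts freely on $[G]$, and likewise $U'K'$ acts freely on $[H]$.

\begin{lemma}\label{lem:21}
Let $\Omega\subset G(\AA^\frkp)$ be compact. If $r$ is sufficiently large, then an equality $zgk=z$ with $z\in[G]$, $g\in\Omega$ and $k\in K_r$ implies $g=1$ and $k=1$.
\end{lemma}

\begin{proof}
Lift $z$ to an element $\tilde z$ of a fixed compact subset of $G(\AA)$. Then $\tilde zgk\tilde z^{-1}$ belongs to a fixed finite subset of $G(F)$, and its $\frkp$-component tends to $1$ uniformly as $r\to\infty$.
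\end{proof}

\subsection{The limit formula}\label{ssec:22}

Fix a level $\UU$. Let $P_r(z,z')$ be the matrix of $P_r$ on $\ell^2(X_r)$, viewed as a function on $[G]\times[G]$. It is bounded by $1$, and $P_r(zk,z'k)=P_r(z,z')$ for $k\in K$. We consider the sum
\begin{equation}\label{tag:21}
M_r(\UU)=\frac1{|X_r'|}\sum_{y,y'\in X_r'}P_r(y,y')\overline{P_r'(y,y')}
=\frac1{|X_r'|}\sum_{\vph,\vph'}\biggl|\sum_{y\in X_r'}\vph(y)\overline{\vph'(y)}\biggr|^2,
\end{equation}
where $\vph$ and $\vph'$ run over orthonormal bases of $P_r\ell^2(X_r)$ and $P_r'\ell^2(X_r')$. It vanishes if $\calf_r\times\calf_r'$ contains no distinguished pair.

For $(g,X)\in\GG$ put
\begin{align*}
\Phi_{g,X}(z)&=\lim_\omega P_r(zg\vep_r(X),z), & \theta_\UU(g,X)&=\int_{[G]}\Phi_{g,X}(z)\,\d z.
\end{align*}
The function $\Phi_{g,X}$ depends only on the coset $(g,X)\UU$, and
\begin{equation}\label{tag:22}
\Phi_{ug,kXk^{-1}}(z)=\Phi_{g,X}(zuk)\qquad(u\in U,\;k\in K).
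\end{equation}
Hence $\theta_\UU$ is bi-$\UU$-invariant, and is invariant under conjugation of $X$ by $K$. Moreover, $\Phi_{g,X}$ is right invariant under $(U\cap gUg^{-1})K_b$ for any $b\geq0$ with $X\in\varpi^{c-b}\frkg_0$. The same is true before taking the limit, so $\lim_\omega$ commutes with the integral over $[G]$. We define $\Phi'_{h,X}$ and $\theta'_{\UU'}$ from $P_r'$.

\begin{theorem}\label{thm:21}
For every level $\UU$ we have
\[\lim_\omega M_r(\UU)=\sum_{(h,X)\in\HH/\UU'}\theta_\UU(h,X)\,\overline{\theta'_{\UU'}(h,X)}.\]
\end{theorem}

The proof occupies the rest of Part I. After shifting $r$ by $c$ and rescaling $X$, we may and do assume there that $c=0$.

\subsection{Matrices over group rings}\label{ssec:23}

Let $\Gamma$ be the group of elements of $G(F)$ whose $\frkp$-component lies in $K$. We view it both in $K$ and in $G(\AA^\frkp)$. It acts freely on $G(\AA^\frkp)/U$. Let $x_1,\dots,x_m$ represent the orbits. Weak approximation gives
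\[X_r=\Gamma\backslash\bigl(G(\AA^\frkp)/U\times K/K_r\bigr)=\bigsqcup_{i=1}^mx_iK/K_r.\]
For a $K$-equivariant operator $A$ on $\ell^2(X_r)$ and $x,y\in G(\AA^\frkp)$ we define $A_{x,y}\in\CC[K/K_r]$ by $A_{x,y}(k)=A(xk,y)$. Then
\begin{equation}\label{tag:23}
A_{\gamma x,\gamma'y}=\gamma A_{x,y}\gamma'^{-1}\qquad(\gamma,\gamma'\in\Gamma).
\end{equation}
The map $A\mapsto(A_{x_i,x_j})$ identifies the algebra of such operators with $\Mat_m(\CC[K/K_r])$. The norm $\bigl(\sum_{i,j}\|A_{x_i,x_j}\|_{\ell^2}^2\bigr)^{1/2}$ is a multiple of the Hilbert--Schmidt norm.

Let $f$ be an integrable bi-$U$-invariant function on $G(\AA^\frkp)$. The Hecke operator $\sum_{g\in G(\AA^\frkp)/U}f(g)R(g)$ corresponds, for every $r$, to the image of the matrix
\begin{equation}\label{tag:24}
\biggl(\sum_{\gamma\in\Gamma}f(x_i^{-1}\gamma x_j)\gamma\biggr)_{i,j}\in\Mat_m(\ell^1(\Gamma)).
\end{equation}

Let $\calh$ be the Hilbert space of bounded sequences $\zeta_r\in\ell^2(K/K_r)$ with the inner product $\lim_\omega\La\zeta_r,\zeta_r'\Ra$, taken modulo null sequences. The group $\Gamma$ acts unitarily on $\calh$ from both sides. Hence $\Mat_m(\calh)$ is a bimodule over $\Mat_m(\ell^1(\Gamma))$. The projections $P_r$ define vectors $P_{x,y}\in\calh$ and a matrix $P=(P_{x_i,x_j})$. Since each $P_r$ is a contraction and $\Gamma$ injects into $K$, we have
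\begin{equation}\label{tag:25}
\|Pu\|\leq\|u\|_2\qquad(u\in\Mat_m(\ell^1(\Gamma))),
\end{equation}
where $\|u\|_2$ is the norm in $\Mat_m(\ell^2(\Gamma))$.

\section{Non-concentration along $H$}\label{sec:3}

\subsection{The projections $\sfE_W$}

As a representation of $\GL_{n+1}(F_\frkp)$, the space $V\otimes_FF_\frkp$ is the sum of $F_\frkp^{n+1}$ and its dual. We give it the supremum norm. For an $E$-subspace $W$ of $V$, an $E$-linear map $\phi:W\to V$ and an integer $j\geq0$, put
\[B_r(W,\phi,j)=\{k\in K\mid\|kx-\phi x\|\leq|\varpi|^{r-j}\|x\|\text{ for all }x\in W\otimes_FF_\frkp\}.\]
This is a union of cosets of $K_r$. Multiplication by the characteristic functions of these sets defines an orthogonal projection $\sfE(W,\phi,j)$ of $\calh$. All these projections commute.

\begin{definition}
Let $\sfE_W$ be the orthogonal projection onto the closed span of the images of $\sfE(W,\phi,j)$ for all $\phi$ and $j$. It acts on $\Mat_m(\calh)$ entry by entry.
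\end{definition}

For $\gamma\in\Gamma$ and $X\in\frkg/\frkg_0$ let $\Delta_{\gamma,X}\in\calh$ be the sequence of characteristic functions of $\gamma\vep_r(X)K_r$.

\begin{lemma}\label{lem:31}
\begin{enumerate}
\item\label{lem:311} $\sfE_W(\gamma\zeta)=\gamma\sfE_W\zeta$ and $\sfE_W(\zeta\gamma)=(\sfE_{\gamma W}\zeta)\gamma$ for $\gamma\in\Gamma$ and $\zeta\in\calh$.
\item\label{lem:312} $\sfE_W\sfE_{W'}=\sfE_{W+W'}$.
\item\label{lem:313} The vectors $\Delta_{\gamma,X}$ form an orthonormal basis of $\sfE_V\calh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (\ref{lem:311}) follows from the equalities
\begin{align*}
\gamma B_r(W,\phi,j)&=B_r(W,\gamma\phi,j), & B_r(\gamma W,\phi,j)\gamma&=B_r(W,\phi\gamma,j).
\end{align*}

Restricting linear maps shows that $\sfE_{W+W'}\leq\sfE_W\sfE_{W'}$. Conversely, write $W+W'=W\oplus W_1$ with $W_1\subset W'$. Given $(\phi,j)$ and $(\phi',j')$, let $\phi''$ be $\phi$ on $W$ and $\phi'$ on $W_1$. Then
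\[B_r(W,\phi,j)\cap B_r(W',\phi',j')\subset B_r(W+W',\phi'',j'')\]
with $j''$ independent of $r$, which proves (\ref{lem:312}).

Suppose that $B_r(V,\phi,j)$ is non-empty for infinitely many $r$. Then $\phi$ is a limit of elements of $K$, so it is an element $\gamma$ of $\Gamma$. For large $r$ the set $B_r(V,\gamma,j)=\gamma K_{r-j}$ is the union of the cosets $\gamma\vep_r(X)K_r$, with $X$ in the fixed finite set $\varpi^{-j}\frkg_0/\frkg_0$. Distinct pairs $(\gamma,X)$ give distinct cosets for large $r$, which proves (\ref{lem:313}).
\end{proof}

\subsection{A unitary Hecke operator}\label{ssec:32}

Choose a split place $w\notin S\cup\{\frkp\}$ such that $x_{i,w}\in U_w$ for all $i$. We identify $G_w$ with $\GL_{n+1}(F_w)$ through its action on the completion of $V$ at a place above $w$, so that $U_w=\GL_{n+1}(\frko_w)$. Give $U_w$ volume one. Let $f$ be the characteristic function of
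\[U_w\diag(\varpi_w,1,\dots,1,\varpi_w^{-1})U_w.\]
For $t\in\RR$ put $f_t=\exp(\sqrt{-1}\,tf)$ in the Banach algebra $L^1(U_w\backslash G_w/U_w)$. Let $u_t$ be the matrix (\ref{tag:24}) attached to the product of $f_t$ with the characteristic function of $\prod_{v\neq w}U_v$.

Since $f$ is self-adjoint, $u_t$ is unitary on every $\ell^2(X_r)$. Thus left and right multiplication by $u_t$ are isometries of $\Mat_m(\calh)$. We also have $u_tP=Pu_t$.

\begin{lemma}\label{lem:32}
Let $W,W'$ be subspaces of $V$ of the same dimension $d$, where $1\leq d\leq n$. Let $u_t^{W',W}$ be the part of $u_t$ supported on $\{\gamma\in\Gamma\mid\gamma W=W'\}$. Then $\|u_t^{W',W}\|_2\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We view the orthogonal projections $\pr_W$ and $\pr_{W'}$ of $V$ as non-scalar elements of $\Mat_{n+1}(F_w)$, which we equip with the supremum norm. If $\gamma W=W'$, then $\gamma^{-1}\pr_{W'}\gamma=\pr_W$. Hence $\gamma$ belongs to the right $U_w$-invariant set
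\[C=\{g\in G_w\mid\|g^{-1}\pr_{W'}g\|\leq\|\pr_W\|\}.\]
The elements $\gamma$ that occur in a given entry of $u_t$ lie in distinct cosets $\gamma U_w$, because $\Gamma$ acts freely on $G(\AA^\frkp)/U$. Therefore
\[\|u_t^{W',W}\|_2^2\leq m^2\int_C|f_t(g)|^2\,\d g.\]

The function $f_t$ is supported on the double cosets of the matrices $a=\diag(\varpi_w^{l_1},\dots,\varpi_w^{l_{n+1}})$ with $l_1\geq\dots\geq l_{n+1}$ and $\sum_il_i=0$. The proportion of $U_waU_w$ contained in $C$ is at most
\[\vol\{k\in U_w\mid|(k^{-1}\pr_{W'}k)_{1,n+1}|\leq|\varpi_w|^{l_1-l_{n+1}}\|\pr_W\|\}.\]
As $\pr_{W'}$ is not scalar, this matrix entry is a non-zero regular function of $k$, and its zero set has measure zero. Given $\epsilon>0$, the proportion is thus at most $\epsilon$ for all but finitely many of these double cosets.

The Satake transform $\hat f$ is a non-constant real analytic function on the compact torus of tempered parameters, and the spherical Plancherel measure is absolutely continuous on this torus \cite{Mac}. The Plancherel formula gives $\int|f_t|^2=1$. By the inversion formula, $t\mapsto f_t(g)$ is the Fourier transform of the image under $\hat f$ of an absolutely continuous measure. This image is again absolutely continuous, so $f_t(g)\to0$ for each $g$ by the Riemann--Lebesgue lemma. We conclude that $\limsup_t\int_C|f_t|^2\leq\epsilon$.
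\end{proof}

\subsection{Concentration near rational points}

\begin{proposition}\label{prop:31}
If $W\neq0$, then $\sfE_WP_{x,y}=\sfE_VP_{x,y}$ for all $x,y\in G(\AA^\frkp)$.
\end{proposition}

\begin{proof}
Put $\eta=P-\sfE_VP$ and $\eta_W=\sfE_W\eta=\sfE_WP-\sfE_VP$. In view of (\ref{tag:23}) and Lemma \ref{lem:31}(\ref{lem:311}), it is enough to show that $\eta_W=0$ for every $W\neq0$. The projection $\sfE_V$ commutes with both actions of $\Mat_m(\ell^1(\Gamma))$. Hence $u_t\eta=\eta u_t$, and (\ref{tag:25}) holds with $\eta$ in place of $P$.

We use descending induction on $d=\dim W$, the case $W=V$ being clear. Let $1\leq d\leq n$. If $W'\neq W''$ both have dimension $d$, then
\[\sfE_{W'}\eta_{W''}=\eta_{W'+W''}=0\]
by Lemma \ref{lem:31}(\ref{lem:312}) and the induction hypothesis. Thus the vectors $\eta_{W'}$ with $\dim W'=d$ are mutually orthogonal. Since $\La\eta,\eta_{W'}\Ra=\|\eta_{W'}\|^2$, Bessel's inequality gives $\sum_{W'}\|\eta_{W'}\|^2\leq\|\eta\|^2$.

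Fix $W$ of dimension $d$. Lemma \ref{lem:31}(\ref{lem:311}) shows that
\[\sfE_W(\zeta u_t^{W',W})=(\sfE_{W'}\zeta)u_t^{W',W}\qquad(\zeta\in\Mat_m(\calh)).\]
Let $\calw$ be a finite set of subspaces of dimension $d$, and take $\zeta=\sum_{W'\notin\calw}\eta_{W'}$. Then $\sfE_{W'}\zeta$ is $0$ for $W'\in\calw$ and is $\sfE_{W'}\eta$ otherwise. Since $u_t=\sum_{W'}u_t^{W',W}$ in $\Mat_m(\ell^1(\Gamma))$, we obtain
\[u_t\eta_W=\sfE_W(u_t\eta)=\sfE_W(\eta u_t)=\sfE_W(\zeta u_t)+\sum_{W'\in\calw}\sfE_W(\eta u_t^{W',W}).\]
It follows that
\[\|\eta_W\|\leq\|\zeta\|+\sum_{W'\in\calw}\|u_t^{W',W}\|_2.\]
Letting $t\to\infty$, we get $\|\eta_W\|\leq\|\zeta\|$ from Lemma \ref{lem:32}. The right hand side tends to zero as $\calw$ grows.
\end{proof}

\section{The first moment}\label{sec:4}

\subsection{Hecke operators at split places}\label{ssec:41}

Let $w\notin S\cup\{\frkp\}$ now be any split place, with residue field of order $q_w$. Let $T_w$ be the Hecke operator of $U_w\diag(\varpi_w,1,\dots,1)U_w$, $T_w^*$ its adjoint and $d_w$ its degree. These two operators commute.

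\begin{lemma}\label{lem:41}
Let $\alpha\neq0$ belong to a non-trivial irreducible constituent $\pi$ of $\scra(G)$. Then there are $\epsilon>0$ and infinitely many split places $w$ such that $T_w^*\alpha=d_w\lambda_w\alpha$ with $\Re\lambda_w\leq1-\epsilon$.
\end{lemma}

\begin{proof}
Suppose first that $\pi=\chi\circ\det$. The character $x\mapsto\chi(x/\bar x)$ is a Hecke character of $E$ of finite order, and it is non-trivial by Hilbert's Theorem 90. It is therefore non-trivial at infinitely many primes of degree one. There $\lambda_w\neq1$ is a root of unity of bounded order.

Otherwise, strong approximation for $\mathrm{SU}(V)$ shows that $\pi_w$ has no non-zero $\SL_{n+1}(F_w)$-invariant vector. Since $n\geq2$, Theorem 1.1 of \cite{Oh} bounds its spherical matrix coefficient by the Harish-Chandra function of $\mathrm{PGL}_2(F_w)$ along any root. This gives $|\lambda_w|\leq2q_w^{-1/2}$.
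\end{proof}

Write $M_\alpha$ for multiplication by a $U_w$-invariant function $\alpha$. We identify $G_w/U_w$ with the set of lattices in $F_w^{n+1}$, with base point $L$. Then $T_w^*M_\alpha T_w$ is a sum over the chains $L\subset L_1\supset L_2$ in which both inclusions have index $q_w$. If $L_2\neq L$, then $L_1=L+L_2$ is determined by $L_2$. Separating the terms with $L_2=L$, we get
\begin{equation}\label{tag:41}
T_w^*M_\alpha T_w=M_{T_w^*\alpha}+O_w(\alpha).
\end{equation}
Here $[O_w(\alpha)\vph](z)$ is a linear combination of the values $\vph(zs)$, for at most $d_w^2$ distinct non-trivial cosets $sU_w$, with coefficients bounded by $\|\alpha\|_\infty$. In particular, $T_wT_w^*=d_w+O_w(1)$.

\subsection{Quantum ergodicity}

\begin{proposition}\label{prop:41}
For every $(g,X)\in\GG$ the function $\Phi_{g,X}$ is constant, with value $\theta_\UU(g,X)$.
\end{proposition}

\begin{proof}
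Put $U_1=U\cap gUg^{-1}$, and take $b$ as in \S\ref{ssec:22}. It suffices to show that $\int\alpha\Phi_{g,X}=0$ whenever $\alpha$ is a $U_1K_b$-invariant vector in a non-trivial irreducible constituent of $\scra(G)$.

Let $\tau$ be the normalized trace on the operators on $\ell^2([G]/U_1K_r)$. Let $A_r$ be the operator with matrix $P_r(zg\vep_r(X),z')$, that is,
\[A_r=[U:U_1]\,R(g\vep_r(X))P_re_U.\]
Its norm is at most $[U:U_1]$, and $\int\alpha\Phi_{g,X}=\lim_\omega\tau(M_\alpha A_r)$.

Let $\Sigma$ be a finite set of places as in Lemma \ref{lem:41}, at each of which $g_w\in U_w$. For $w\in\Sigma$ the operator $A_r$ commutes with $T_w$, so
\[\tau(T_w^*M_\alpha T_wA_r)=\tau(M_\alpha A_rT_wT_w^*).\]
Put $O(\alpha)=\sum_{w\in\Sigma}d_w^{-1}O_w(\alpha)$. We substitute (\ref{tag:41}), divide by $d_w$ and sum over $w$ to get
\[\sum_{w\in\Sigma}(1-\lambda_w)\,\tau(M_\alpha A_r)=\tau(O(\alpha)A_r)-\tau(M_\alpha A_rO(1)).\]
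When $r$ is large, Lemma \ref{lem:21} shows that for each $z$ the points $zs$ occurring in $O(\alpha)$ are distinct in $[G]/U_1K_r$. Hence $\tau(O(\alpha)O(\alpha)^*)\leq|\Sigma|\,\|\alpha\|_\infty^2$, and similarly for $O(1)$. The Cauchy--Schwarz inequality now gives
\[\epsilon|\Sigma|\,\biggl|\int_{[G]}\alpha\Phi_{g,X}\biggr|\leq2[U:U_1]\,\|\alpha\|_\infty|\Sigma|^{1/2}.\]
The proof is complete on letting $|\Sigma|\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:21}}

Put $\Gamma'=\Gamma\cap H(F)$. Let $y_1,\dots,y_{m'}$ represent $\Gamma'\backslash H(\AA^\frkp)/U'$. Extending functions by zero from $K'/K_r'$ to $K/K_r$, we obtain vectors $P'_{y_a,y_b}\in\calh$ from the projections $P_r'$. By definition
\[\lim_\omega M_r(\UU)=\frac1{m'}\sum_{a,b}\La P_{y_a,y_b},P'_{y_a,y_b}\Ra.\]
Since $K'$ fixes $\bfe$, the vector $P'_{y_a,y_b}$ lies in $\sfE_{E\bfe}\calh$. Proposition \ref{prop:31} and Lemma \ref{lem:31}(\ref{lem:313}) therefore give
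\[\La P_{y_a,y_b},P'_{y_a,y_b}\Ra=\La\sfE_VP_{y_a,y_b},P'_{y_a,y_b}\Ra
=\sum_{\gamma,X}\La P_{y_a,y_b},\Delta_{\gamma,X}\Ra\overline{\La P'_{y_a,y_b},\Delta_{\gamma,X}\Ra}.\]
The last factor vanishes unless $\gamma\vep_r(X)\in K'K_r$ for infinitely many $r$. This forces first $\gamma\in\Gamma'$, and then $X\in\frkh+\frkg_0$.

Let $\gamma\in\Gamma'$ and $X\in\frkh$, and put $h=y_b^{-1}\gamma^{-1}y_a\in H(\AA^\frkp)$. By (\ref{tag:23}) the two inner products are $\Phi_{h,X}(y_b)$ and $\Phi'_{h,X}(y_b)$. For fixed $b$, the coset $hU'$ runs exactly once over $H(\AA^\frkp)/U'$ as $(a,\gamma)$ varies. Proposition \ref{prop:41} yields the absolutely convergent expansion
\[\lim_\omega M_r(\UU)=\sum_{(h,X)\in\HH/\UU'}\theta_\UU(h,X)\cdot\frac1{m'}\sum_b\overline{\Phi'_{h,X}(y_b)}.\]

We replace $(h,X)$ by $(uh,kXk^{-1})$ and average over $(u,k)\in U'\times K'$. The orbits of this action are finite, and $\theta_\UU$ is constant on them. By (\ref{tag:22}) for $H$, the term $\Phi'_{h,X}(y_b)$ is replaced by the mean of $\Phi'_{h,X}$ over $y_bU'K'$. These $m'$ sets partition $[H]$ into parts of equal measure, so the second factor becomes $\overline{\theta'_{\UU'}(h,X)}$. \qed

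\part{Local and $p$-adic Theory}

\section{Positivity of the limit}\label{sec:5}

\subsection{Plancherel measures}\label{ssec:51}

Put $\UU_0=U_0\times\frkg_0$, and normalize Haar measures so that $\frkg_0$ and each $U_{0,v}$ have volume one. Let $\scrc$ be the convolution algebra of locally constant, compactly supported functions on $\GG$ that are bi-invariant under $U_{0,v}$ for all $v\notin S\cup\{\frkp\}$. We define measure spaces $(\frkX_v,\mu_v)$ as follows:
\begin{itemize}
\item for $v\in S$, the tempered dual of $G_v$ with its Plancherel measure;
\item for $v\notin S\cup\{\frkp\}$, the spherical part of the tempered dual, which has Plancherel measure one;
\item for $v=\frkp$, the group $\frkg$ with its Haar measure.
\end{itemize}
In the last case $\xi\in\frkg$ stands for the character $X\mapsto\psi(\tr\xi X)$, where $\psi$ is an additive character of $F_\frkp$ of conductor $\frko$. Let $(\frkX,\mu)$ be the product of these spaces. The Plancherel formula reads $f(1)=\int_\frkX\tr\rho(f)\,\d\mu(\rho)$ for $f\in\scrc$. We will also use the fact that a bounded operator on the $L^2$-completion of $\scrc$ that commutes with left and right convolutions is multiplication by a unique element of $L^\infty(\frkX,\mu)$ (see \cite[\S18.8]{Dix}).

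Let $\UU$ be a level, or $\UU_0$. Put
\begin{align*}
\d\mu_\UU(\rho)&=\vol(\UU)\dim\rho^\UU\,\d\mu(\rho), & \phi_\rho(x)&=\frac{\tr(\rho(x)e_\UU)}{\dim\rho^\UU}\quad(x\in\GG).
\end{align*}
Then $\mu_\UU$ is a product of probability measures $\mu_{\UU,v}$, and $\phi_\rho$ is a product of local functions $\phi_{\rho_v}$. The map
\begin{equation}\label{tag:51}
a\mapsto\check a=\int_\frkX a(\rho)\phi_\rho\,\d\mu_\UU(\rho)
\end{equation}
is an isometry of $L^2(\mu_\UU)$ into $\ell^2(\GG/\UU)$. It takes $1$ to the characteristic function of $\UU$, and the same holds at each place. We make the same definitions for $H$.

\subsection{The density of a sequence of families}

\begin{proposition}\label{prop:51}
There is a measurable function $a:\frkX\to[0,1]$ with the following properties:
\begin{enumerate}
\item\label{prop:511} for every level $\UU$ the function $\theta_\UU$ is the transform {\rm(\ref{tag:51})} of $a$;
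\item\label{prop:512} $\int_\frkX a\,\d\mu_{\UU_0}=\lim_\omega\delta_r(\calf_r)$;
\item\label{prop:513} for each $s\in\GL_{n+1}(F_\frkp)$, conjugating the variable $\xi\in\frkX_\frkp$ by $s$ leaves $a$ unchanged almost everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
For $f\in\scrc$ and large $r$ we define an operator on $\scra(G)$ by
\[R_r(f)=\int_\GG f(g,X)R(g\vep_r(X))\,\d g\,\d X.\]
If $f$ is bi-invariant under the level $\UU=U\times\varpi^c\frkg_0$, then
\[R_r(f)=\vol(\UU)\sum_{(g,X)\in\GG/\UU}f(g,X)R(g\vep_r(X))e_{UK_{r+c}},\]
which has finite rank. For fixed $X_1,X_2$ and large $r$ we have $\vep_r(X_1)\vep_r(X_2)\in\vep_r(X_1+X_2)K_{r+c}$. Hence $R_r(f_1*f_2)=R_r(f_1)R_r(f_2)$ and $R_r(f^*)=R_r(f)^*$ once $r$ is large in terms of the functions.

Put $N_r=|[G]/U_0K_r|$. Lemma \ref{lem:21} shows that $N_r=\vol(\UU)|X_r|$ for large $r$. It follows that
\begin{equation}\label{tag:52}
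\Theta(f):=\lim_\omega\frac{\tr(R_r(f)P_r)}{N_r}=\sum_{x\in\GG/\UU}f(x)\theta_\UU(x).
\end{equation}
If $P_r$ is replaced by the identity, then $\theta_\UU$ becomes the characteristic function of $\UU$, again by Lemma \ref{lem:21}, and the limit becomes $f(1)$. Since $P_r$ is an orthogonal projection that commutes with $G(\AA)$, we get
\begin{align*}
0\leq\Theta(f^**f)&\leq\|f\|_{L^2}^2, & \Theta(f_1*f_2)&=\Theta(f_2*f_1).
\end{align*}
Thus $\Theta(f_2^**f_1)=\La Af_1,f_2\Ra$ for an operator $0\leq A\leq1$ that commutes with left and right convolutions. Let $a$ be the corresponding function on $\frkX$. Taking for $f_2$ the idempotent of a small level, we obtain
\[\Theta(f)=\int_\frkX a(\rho)\tr\rho(f)\,\d\mu(\rho).\]

Comparison with (\ref{tag:52}) proves (\ref{prop:511}), and the characteristic function of $\UU_0$ gives (\ref{prop:512}). Conjugating the variable $X$ of $f$ by $s$ conjugates $R_r(f)$ by $R(s)$. This does not change $\Theta(f)$, so (\ref{prop:513}) follows from the uniqueness of $a$.
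\end{proof}

The same proof attaches a function $a'$ on $\frkX'$ to the sequence $\calf_r'$.

\subsection{The Ichino--Ikeda integrals}\label{ssec:53}

Let $v\neq\frkp$ be a finite place, and let $\pi_v$ and $\sigma_v$ be irreducible tempered representations of $G_v$ and $H_v$. We recall three facts about the integral
\[I_v(\vph\otimes\bar\vph')=\int_{H_v}\La\pi_v(h)\vph,\vph\Ra\overline{\La\sigma_v(h)\vph',\vph'\Ra}\,\d h.\]
\begin{enumerate}
\item[(L$_1$)] For unit vectors fixed by given open compact subgroups, the integrand is bounded by an integrable function independent of $\pi_v$ and $\sigma_v$, namely a multiple of the product of the two Harish-Chandra functions (\cite{CHH}, \cite[\S2]{NHar}).
\item[(L$_2$)] $I_v$ defines a positive semi-definite Hermitian form on $\pi_v\otimes\bar\sigma_v$. It is non-zero if and only if $\Hom_{H_v}(\pi_v,\sigma_v)\neq0$ (\cite[\S6]{SV}, \cite{BP}). This condition always holds if $v$ splits, since tempered representations of general linear groups are generic \cite{JPSS}.
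\item[(L$_3$)] If $v$ is unramified and the vectors are spherical unit vectors, then $I_v$ is a quotient of finite values of local $L$-factors \cite[Theorem 2.12]{NHar}. In particular it is not zero.
\end{enumerate}

Fix a level $\UU$, and put
\[J_v(\pi_v,\sigma_v)=\sum_{h\in H_v/U_v'}\phi_{\pi_v}(h)\overline{\phi'_{\sigma_v}(h)}.\]
This is a positive multiple of the trace of $I_v$ on $\pi_v^{U_v}\otimes\bar\sigma_v^{U_v'}$, so $J_v\geq0$. By (L$_1$) and the remark after (\ref{tag:51}), its integral in either variable, against $\mu_{\UU,v}$ or $\mu'_{\UU',v}$, is $1$. Hence
\[\kappa_v=J_v\cdot(\mu_{\UU,v}\otimes\mu'_{\UU',v})\]
is a probability measure with marginals $\mu_{\UU,v}$ and $\mu'_{\UU',v}$.

The measure $\mu_{\UU,\frkp}$ is the Haar probability measure on $\varpi^{-c}\frkg_0$. Let $\kappa_\frkp$ be its image under $\xi\mapsto(\xi,\xi')$. The product $\kappa_\UU=\prod_v\kappa_v$ is a probability measure on $\frkX\times\frkX'$ with marginals $\mu_\UU$ and $\mu'_{\UU'}$.

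\begin{proposition}\label{prop:52}
For every level $\UU$ we have
\[\lim_\omega M_r(\UU)=\int_{\frkX\times\frkX'}a(\rho)a'(\rho')\,\d\kappa_\UU(\rho,\rho').\]
\end{proposition}

\begin{proof}
By Theorem \ref{thm:21} and Proposition \ref{prop:51}(\ref{prop:511}) it suffices to prove that
\[\sum_{x\in\HH/\UU'}\check b(x)\overline{\check b'(x)}=\int b(\rho)\overline{b'(\rho')}\,\d\kappa_\UU\]
for $b\in L^2(\mu_\UU)$ and $b'\in L^2(\mu'_{\UU'})$. Both sides are bounded by $\|b\|\,\|b'\|$. We may therefore assume that $b$ and $b'$ are products of bounded local functions, almost all equal to $1$. Both sides then factor. At $v\neq\frkp$ the identity follows from (L$_1$) and Fubini's theorem. At $\frkp$ it is Parseval's formula for $\frkh/\varpi^c\frkh_0$, because $\tr\xi X=\tr\xi'X$ for $X\in\frkh$.
\end{proof}

\subsection{The local integral at $\frkp$}

\begin{lemma}\label{lem:51}
Let $A$ and $A'$ be bounded non-negative measurable functions on $\frkg$ and $\frkh$, neither of which vanishes almost everywhere. Assume that conjugation by each element of $\GL_{n+1}(F_\frkp)$, respectively $\GL_n(F_\frkp)$, preserves them almost everywhere. Then $\int_\frkg A(\xi)A'(\xi')\,\d\xi>0$.
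\end{lemma}

\begin{proof}
Replace $A$ by the average of its conjugates against a probability measure equivalent to the Haar measure. This changes $A$ only on a null set, and makes $\{A>0\}$ exactly invariant under conjugation. Let $\chi(\xi)$ be the characteristic polynomial of $\xi$. On the open set where it is separable, whose complement is null, $\chi$ is a submersion whose fibers are conjugacy classes. Hence $A>0$ on $\chi^{-1}(Y)$ for some set $Y$ of monic polynomials of positive measure. We treat $A'$ in the same way and obtain $Y'$. It remains to show that the inverse image of $Y\times Y'$ under $\Psi(\xi)=(\chi(\xi),\chi(\xi'))$ has positive measure.

Let $Q$ and $Q'$ be monic polynomials of degrees $n+1$ and $n$. Let $C$ be the matrix of multiplication by $y$ on $F_\frkp[y]/(Q')$ in the basis $1,y,\dots,y^{n-1}$, and let $\alpha$ be the first basis vector. For a row vector $\beta$ and a scalar $d$ we have
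\[\det\left(x-\begin{bmatrix}C&\alpha\\ \beta&d\end{bmatrix}\right)=(x-d)Q'(x)-\beta\operatorname{adj}(x-C)\alpha.\]
The entries of $\operatorname{adj}(x-C)\alpha$ are the coefficients in $y$ of $(Q'(x)-Q'(y))/(x-y)$. They are monic in $x$ of degrees $n-1,\dots,0$. Thus there are unique $d$ and $\beta$ for which the determinant is $Q$, and they depend polynomially on $(Q,Q')$.

This gives a section of $\Psi$, along which $\Psi$ is a submersion. Choose $(Q,Q')$ so that each of its neighborhoods meets $Y\times Y'$ in a set of positive measure. Near the corresponding point of the section, $\Psi$ is a projection in suitable analytic coordinates, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:13}}

Suppose that the theorem fails for $\epsilon$. Then for $r$ in an infinite set there are families $\calf_r$ and $\calf_r'$ of density at least $\epsilon$ whose product contains no distinguished pair. Take both families empty for the other $r$, and choose $\omega$ to contain this infinite set. By (\ref{tag:21}) and Proposition \ref{prop:52},
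\begin{equation}\label{tag:53}
\int a(\rho)a'(\rho')\,\d\kappa_\UU=0\qquad\text{for every level }\UU.
\end{equation}

We first remove the unramified places. Let $T$ be a finite set of places outside $S\cup\{\frkp\}$, and let $a_T$ and $a_T'$ be the averages of $a$ and $a'$ over the variables in $T$. For $v\in T$ the measure $\kappa_v$ has the same null sets as $\mu_v\otimes\mu_v'$, by (L$_3$). Since $aa'\geq0$, equation (\ref{tag:53}) remains true when $\kappa_v$ is replaced by $\mu_v\otimes\mu_v'$ for all $v\in T$. In other words, $\int a_Ta_T'\,\d\kappa_\UU=0$.

Let $\bar a(\pi_S,\xi)$ be the average of $a$ over all the variables outside $S\cup\{\frkp\}$. It does not depend on $\UU$. Functions of finitely many variables are dense in $L^2(\mu_\UU)$, so $a_T\to\bar a$ in this space as $T$ grows. The same holds for $a'$. Writing $J_S=\prod_{v\in S}J_v$, we obtain
\begin{equation}\label{tag:54}
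\iint J_S(\pi_S,\sigma_S)\int_{\varpi^{-c}\frkg_0}\bar a(\pi_S,\xi)\bar a'(\sigma_S,\xi')\,\d\xi\;\d\mu_{\UU,S}(\pi_S)\,\d\mu'_{\UU',S}(\sigma_S)=0.
\end{equation}

Now let $\UU$ run through a decreasing sequence of levels in which $\prod_{v\in S}U_v$ shrinks to $\{1\}$ and $c\to\infty$. By (loc) and (L$_2$), for almost every pair $(\pi_S,\sigma_S)$ with respect to $\mu_{\UU_0,S}\otimes\mu'_{\UU_0',S}$ we have $J_S(\pi_S,\sigma_S)>0$ at all sufficiently late levels. Hence (\ref{tag:54}) shows that
\[\int_\frkg\bar a(\pi_S,\xi)\bar a'(\sigma_S,\xi')\,\d\xi=0\]
for almost every such pair. Put
\begin{align*}
A(\xi)&=\int\bar a(\pi_S,\xi)\,\d\mu_{\UU_0,S}(\pi_S), & A'(\xi')&=\int\bar a'(\sigma_S,\xi')\,\d\mu'_{\UU_0',S}(\sigma_S).
\end{align*}
Then $\int_\frkg A(\xi)A'(\xi')\,\d\xi=0$. On the other hand, Proposition \ref{prop:51} shows that $A$ and $A'$ are invariant under conjugation, and that $\int_{\frkg_0}A\geq\epsilon$ and $\int_{\frkh_0}A'\geq\epsilon$. This contradicts Lemma \ref{lem:51}. \qed

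\section{The big Hecke algebras}\label{sec:6}

\subsection{A rank estimate}

Let $e$ be the absolute ramification index of $F_\frkp$. By Lemma \ref{lem:21} we can fix a multiple $s\geq2e$ of $e$ such that $K_s$ and $K_s'$ act freely on $[G]/U_0$ and $[H]/U_0'$. These are uniform pro-$p$ groups. Their subgroups of $p^j$th powers are $K_{r_j}$ and $K'_{r_j}$, where $r_j=s+ej$.

The next lemma is a variant of the estimate of M.~Harris for Iwasawa modules \cite{MHar}. We need it uniformly in the coefficients $c_i$.

\begin{lemma}\label{lem:61}
Let $t_1,\dots,t_d\in\TT$ be linearly independent over $\calo$. Then there is $\delta>0$ such that, for all sufficiently large $j$ and all non-zero $(c_1,\dots,c_d)\in\overline\QQ_p^{\,d}$,
\[\delta_{r_j}\Bigl(\Bigl\{\pi\in\Pi(G,U_0)\Bigm|\sum_ic_i\lambda_\pi(t_i)\neq0\Bigr\}\Bigr)\geq\delta.\]
The same holds for $H$.
\end{lemma}

\begin{proof}
Let $l$ be the number of $K_s$-orbits in $[G]/U_0$, and $D$ the dimension of $K_s$. Then $[G]/U_0K_{r_j}$ has $lp^{jD}$ elements. The density in question is the rank of $\sum_ic_it_i$ on the functions on this set, divided by $lp^{jD}$.

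As in \S\ref{ssec:23}, the algebra $\TT_r$ embeds into $\Mat_l(\calo[K_s/K_r])$ for $r\geq s$, compatibly in $r$. Thus $\TT$ embeds into $\Mat_l(\calo[[K_s]])$. Let $\tau_1,\dots,\tau_d$ be an $\calo$-basis of the intersection of this matrix algebra with $\sum_i\calo[1/p]t_i$. Their reductions are linearly independent over the residue field $\FF$ of $\calo$. They remain so modulo $\mathfrak J^b$ for some $b$, where $\mathfrak J$ is the augmentation ideal of $\FF[[K_s]]$.

After scaling, $\sum_ic_it_i$ is a combination of the $\tau_i$ with integral coefficients, one of which is a unit. Its reduction therefore has an entry $\lambda\in\overline\FF_p\otimes\FF[[K_s]]$ of $\mathfrak J$-adic order less than $b$.

The graded ring of $\FF[[K_s]]$ is a polynomial ring in the symbols $Z_i$ of $g_i-1$, where $g_1,\dots,g_D$ are topological generators of $K_s$ \cite[Theorem 7.24]{DDMS}. The graded ring of $\overline\FF_p[K_s/K_{r_j}]$ is thus a quotient of
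\[\overline\FF_p[Z_1,\dots,Z_D]/(Z_1^{p^j},\dots,Z_D^{p^j}),\]
and it equals this ring because the dimensions agree. Multiplication by the symbol of $\lambda$ is injective on the polynomials of degree less than $p^j-b$ in each variable. Hence $\lambda$ has rank at least $(p^j-b)^D$ on $\overline\FF_p[K_s/K_{r_j}]$. The rank of $\sum_ic_it_i$ in characteristic zero is at least as large. Since $b$ does not depend on the $c_i$, we may take $\delta=1/(2l)$.
\end{proof}

\subsection{Large rectangles}

The following lemma is a special case of the density theorem for semi-algebraic relations in \cite{FGLNP}. We recall how it follows from \cite{APPRS}.

\begin{lemma}\label{lem:62}
For $d\geq1$ and $\delta>0$ there is $\epsilon>0$ with the following property. Let $A,B$ be non-empty finite multisets in $\CC^d$ such that $\sum_ix_iy_i\neq0$ for at least $\delta|A||B|$ pairs $(x,y)\in A\times B$. Then there are $A_1\subset A$ and $B_1\subset B$, with $|A_1|\geq\epsilon|A|$ and $|B_1|\geq\epsilon|B|$, such that $\sum_ix_iy_i$ vanishes nowhere on $A_1\times B_1$.
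\end{lemma}

\begin{proof}
By \cite[Theorem 1.3]{APPRS}, any two finite multisets in $\RR^N$ have subsets of relative size at least $2^{-N-1}$ on whose product the inner product is either always negative or always non-negative. Apply this successively to the real and imaginary parts of $\pm\sum_ix_iy_i$. We obtain $\eta>0$, depending only on $d$, such that every rectangle in $A\times B$ contains a rectangle of relative size at least $\eta$ on which $\sum_ix_iy_i$ vanishes either everywhere or nowhere.

The complement of this rectangle is a disjoint union of two rectangles, to which we apply the same statement. After $k$ rounds we have fewer than $2^k$ such rectangles, and they cover all but a proportion $(1-\eta)^k$ of $A\times B$. Choose $k$ with $(1-\eta)^k\leq\delta/2$. Then one of the rectangles without zeros has relative size at least $\epsilon=2^{-k-1}\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:12}}

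The algebra $\TT$ is torsion-free over $\calo$, so we can write $t=\sum_{i=1}^dt_i\otimes t_i'$ with $t_1,\dots,t_d$ linearly independent and $t_1'\neq0$. Let $r=r_j$ be large. Let $A$ be the multiset in which each $\pi\in\Pi(G,U_0)$ contributes the vector $(\lambda_\pi(t_i))_i\in\overline\QQ_p^{\,d}\simeq\CC^d$ with multiplicity $\dim\scra(G)[\pi]^{U_0K_r}$. Define $B$ similarly from the vectors $(\lambda_\sigma(t_i'))_i$.

Apply Lemma \ref{lem:61} to $t_1'$ and to $t_1,\dots,t_d$, and let $\delta$ be the smaller constant. The representations $\sigma$ with $\lambda_\sigma(t_1')\neq0$ have density at least $\delta$. For each of them, the representations $\pi$ with $(\lambda_\pi\otimes\lambda_\sigma)(t)\neq0$ have density at least $\delta$. Thus Lemma \ref{lem:62} applies with $\delta^2$. It gives families $\calf$ and $\calf'$, of density at least some $\epsilon>0$ independent of $j$, such that $(\lambda_\pi\otimes\lambda_\sigma)(t)\neq0$ on $\calf\times\calf'$. When $j$ is large, Theorem \ref{thm:13} provides a distinguished pair in $\calf\times\calf'$. \qed

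\subsection{Proof of Theorem \ref{thm:11}}

Since each $\TT_r$ is finite over $\calo$, the algebra $\TT_\frkm$ is a direct factor of $\TT$, and likewise for $\TT'_{\frkm'}$. Hence $\TT_\frkm\otimes_\calo\TT'_{\frkm'}$ is a non-zero direct factor of $\TT\otimes_\calo\TT'$. Theorem \ref{thm:12} shows that the distinguished pairs $(\pi,\sigma)$ for which $\lambda_\pi\otimes\lambda_\sigma$ factors through it are Zariski dense in its spectrum. In particular, such pairs exist.

For such a pair, $\lambda_\pi$ and $\lambda_{\pi_0}$ have the same reduction. The primes of $E$ that are split over $F$ have density one, so $\bar\rho_\pi\simeq\bar\rho_{\pi_0}$ by the Chebotarev and Brauer--Nesbitt theorems. Similarly $\bar\rho_\sigma\simeq\bar\rho_{\sigma_0}$. Thus $\rho_\pi$ and $\rho_\sigma$ are irreducible, and $\BC(\pi)$ and $\BC(\sigma)$ are cuspidal. Being regular algebraic and conjugate self-dual, they are Hermitian in the sense of \cite[Definition 1.5]{BLZZ}.

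The Gan--Gross--Prasad conjecture is proved for such representations in \cite[Theorem 1.8]{BLZZ}: if the integral over $[H]$ of the product of two automorphic forms is non-zero, then so is the central value of the Rankin--Selberg $L$-function of their base changes. Applying it to $\pi$ and $\bar\sigma\simeq\sigma^\vee$, we conclude that
\[L\bigl(\tfrac12,\BC(\pi)\times\BC(\sigma)^\vee\bigr)\neq0,\]
which completes the proof. \qed

\begin{thebibliography}{FGLNP12}

\bibitem[APPRS05]{APPRS}
N.~Alon, J.~Pach, R.~Pinchasi, R.~Radoi\v{c}i\'c, and M.~Sharir, \emph{Crossing patterns of semi-algebraic sets}, J. Combin. Theory Ser. A \textbf{111} (2005), 310--326.

\bibitem[BP16]{BP}
R.~Beuzart-Plessis, \emph{La conjecture locale de Gross--Prasad pour les repr\'esentations temp\'er\'ees des groupes unitaires}, M\'em. Soc. Math. Fr. \textbf{149} (2016).

\bibitem[BLZZ21]{BLZZ}
R.~Beuzart-Plessis, Y.~Liu, W.~Zhang, and X.~Zhu, \emph{Isolation of cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of Math. (2) \textbf{194} (2021), 519--584.

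\bibitem[BL03]{BL}
J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem[BLL16]{BLL}
S.~Brooks, E.~Le Masson, and E.~Lindenstrauss, \emph{Quantum ergodicity and averaging operators on the sphere}, Int. Math. Res. Not. (2016), 6034--6064.

\bibitem[CH13]{CH}
G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. \textbf{1} (2013), 53--73.

\bibitem[CV07]{CV}
C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser., vol.~320, 2007, pp.~121--186.

\bibitem[CHH88]{CHH}
M.~Cowling, U.~Haagerup, and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem[Dix77]{Dix}
J.~Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

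\bibitem[DDMS99]{DDMS}
J.~D. Dixon, M.~P.~F. du Sautoy, A.~Mann, and D.~Segal, \emph{Analytic pro-$p$ groups}, second ed., Cambridge University Press, 1999.

\bibitem[FGLNP12]{FGLNP}
J.~Fox, M.~Gromov, V.~Lafforgue, A.~Naor, and J.~Pach, \emph{Overlap properties of geometric expanders}, J. Reine Angew. Math. \textbf{671} (2012), 49--83.

\bibitem[Gre94]{Gre}
R.~Greenberg, \emph{Elliptic curves and $p$-adic deformations}, Elliptic curves and related topics, CRM Proc. Lecture Notes, vol.~4, 1994, pp.~101--110.

\bibitem[Gue11]{Gue}
L.~Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. \textbf{147} (2011), 1022--1058.

\bibitem[Har79]{MHar}
M.~Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. \textbf{39} (1979), 177--245; correction, ibid. \textbf{121} (2000), 105--108.

\bibitem[Har14]{NHar}
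R.~N. Harris, \emph{The refined Gross--Prasad conjecture for unitary groups}, Int. Math. Res. Not. (2014), 303--389.

\bibitem[Jan]{Jan}
F.~Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values}, arXiv:1708.02616.

\bibitem[JPSS83]{JPSS}
H.~Jacquet, I.~I. Piatetski-Shapiro, and J.~A. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983), 367--464.

\bibitem[KMSW]{KMSW}
T.~Kaletha, A.~M\'inguez, S.~W. Shin, and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.

\bibitem[Lab11]{Lab}
J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, On the stabilization of the trace formula, Int. Press, 2011, pp.~429--470.

\bibitem[Liu]{Liu}
Y.~Liu, \emph{Anticyclotomic $p$-adic $L$-functions for Rankin--Selberg product}, arXiv:2306.07039.

\bibitem[Mac71]{Mac}
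I.~G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem[MRY]{MRY}
P.~Michel, D.~Ramakrishnan, and L.~Yang, \emph{Bessel periods on $U(2,1)\times U(1,1)$, relative trace formula and non-vanishing of central $L$-values}, arXiv:2309.08490.

\bibitem[NV21]{NV}
P.~D. Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021), 1--209.

\bibitem[Non]{SO}
\emph{Nonvanishing of central $L$-values for definite $\mathrm{SO}(n+1)\times\mathrm{SO}(n)$ via equidistribution of stabilizer orbits}, arXiv:2612.44185.

\bibitem[Oh02]{Oh}
H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002), 133--192.

\bibitem[Pop06]{Pop}
S.~Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. \textbf{165} (2006), 369--408.

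\bibitem[RS94]{RS}
Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994), 195--213.

\bibitem[SV17]{SV}
Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem[Vat02]{Vat}
V.~Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002), 1--46.

\bibitem[Zha14]{Zha}
W.~Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. (2) \textbf{180} (2014), 971--1049.

\end{thebibliography}

\end{document}
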